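\documentclass[a4paper,11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsfonts,amsthm}
\usepackage[T1]{fontenc}

\numberwithin{equation}{section}
\newtheorem{teo}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{defi}[equation]{Definition}
\newtheorem{ques}[equation]{Question}
\theoremstyle{definition}
\newtheorem{rem}[equation]{Remark}
\renewcommand{\thesubsection}{\thesection.\Alph{subsection}}

\newcommand{\eps}{\epsilon}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\qq}{\mathbb{Q}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\pgen}[1]{\langle #1 \rangle}

\title{Harmonic cocycles and the gap in the growth of groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Cocycles built from random walks are used to widen the gap above polynomial growth. More precisely, a finitely generated group whose balls satisfy $|B_n| \preceq n^{(\ln n)^{1/10}}$ is virtually nilpotent. The threshold of Shalom \& Tao for general groups is $n^{(\ln\ln n)^c}$, so one of their two logarithms is removed, under a hypothesis made at all large scales. The same gap holds for the probability of return and for the entropy.

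The entropy of the walk produces an approximate isometric action on a Euclidean space of small dimension. A quantitative form of Bieberbach's argument then lowers this dimension until it is bounded.
\end{abstract}

\section{Introduction}

In what follows $G$ is a group with a finite symmetric generating set $S$, $|g|$ is the word length and $B_n = \{ g \in G \mid |g| \leq n\}$. The lazy random walk has step distribution $P = \tfrac12 \delta_e + \tfrac{1}{2|S|}\sum_{s \in S} \delta_s$, and $P^{(n)}$ is its law at time $n$. The remaining notation is set in \S\ref{sdefi}.

\begin{teo}\label{tmain}
Assume there is a $K>0$ so that
\[ \tag{SG}\label{eqsg}
|B_n| \leq \exp\big( K (\ln n)^{11/10} \big) \qquad \text{for all } n \geq 2 .
\]
Then $G$ is virtually nilpotent.
\end{teo}

Gromov \cite{Gro} proved that groups of polynomial growth are virtually nilpotent, and Grigorchuk \cite{Gri84} constructed groups whose growth is neither polynomial nor exponential. How close such a growth can come to being polynomial is known as the gap problem. Grigorchuk conjectures that it is always $\succeq e^{\sqrt n}$, see \cite{Gri14}. Gaps of stretched exponential size are known in several classes of groups (see \S\ref{stab}).

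For arbitrary groups, the best bound of which the author is aware is due to Shalom \& Tao \cite{ST}, who build on Kleiner \cite{Kle}: for some $c>0$, if $|B_n| \leq n^{c(\ln\ln n)^c}$ for one $n>1/c$, then $G$ is virtually nilpotent. This does not exclude a growth such as $n^{\ln\ln n}$. Theorem \ref{tmain} excludes it, together with $n^{(\ln\ln n)^A}$ for every $A$ and $n^{(\ln n)^a}$ for every $a \in\, ]0,\tfrac1{10}]$.

The gap passes to the random walk. Let $H(P^{(n)}) = -\sum_g P^{(n)}(g) \ln P^{(n)}(g)$ be the entropy.

\begin{cor}\label{tret}
Assume that, for some $K>0$ and all $n \geq 2$, either $P^{(n)}(e) \geq \exp\big(-K(\ln n)^{11/10}\big)$ or $H(P^{(n)}) \leq K(\ln n)^{11/10}$. Then $G$ is virtually nilpotent.
\end{cor}

Most of the work goes into the following statement, from which Theorem \ref{tmain} is deduced in \S\ref{snil}.

\begin{teo}\label{tact}
If $G$ is infinite and satisfies \eqref{eqsg}, then it acts by isometries on a finite dimensional Euclidean space with unbounded orbits.
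\end{teo}

\textbf{Scope of Theorem \ref{tmain}:} Grigorchuk's conjecture is not proved here, nor is any gap of the form $e^{n^c}$. Also, \eqref{eqsg} is required at all large scales, whereas \cite{ST} needs only one scale and gives effective bounds. So Theorem \ref{tmain} widens the gap but does not contain the finitary theorem of \cite{ST}. The exponent $\tfrac{11}{10}$ has not been optimised.

\textbf{Method:} The first step resembles the argument which Gournay \cite[\S3]{Gou} used to bound compression exponents. One forms cocycles from the coboundaries of $P^{(n)}$, divided by their gradient. The gradient is governed by an increment in $n$ of the return probability (here, of the entropy), so a bound on the volume makes it small at well chosen times.

In \S\ref{srw} this yields an isometric action on $\rr^D$ which respects the group law on a ball of radius $e^t$ up to an error $e^{-t}$, with $D$ of order at most $t^{1/10}$. In \S\ref{sdesc} it is shown that $D$ can be replaced by $D^{1/3}$ at the cost of dividing $t$ by $D^6$. The reason is that the action is very close to being crystallographic, and its lattice of translations is already visible in a ball of radius $e^{6D^3}$. At that much smaller scale, \eqref{eqsg} leaves room for a rank of order at most $D^{3/10}$. Repeating this step bounds the dimension.

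\textbf{Borrowed ideas:} Lemma \ref{tent} is of a type found in Erschler \& Karlsson \cite{EK} and in Benjamini, Duminil-Copin, Kozma \& Yadin \cite{BDKY}. Lemma \ref{tsmall} is a quantitative version of Ozawa's proof of Gromov's theorem \cite{Oza}; see also Erschler \& Ozawa \cite{EO}. Approximate representations, nets in the orthogonal group and commutators of elements close to the identity all appear in \cite{ST}. The commutation argument goes back to Frobenius and Bieberbach (see Buser \cite{Bus}), and counting products to contradict slow growth goes back to Milnor \cite{Mil}. The new ingredient is the induction on the dimension (Proposition \ref{tdesc}), which replaces the induction on the degree of growth.

\section{Definitions and first estimates}\label{sdefi}

Write $v(r) = \ln |B_r|$. Hypothesis \eqref{eqsg} passes, with another $K$, to other generating sets, to quotients and to finitely generated subgroups. The letter $C$ stands for constants depending only on $K$ and $|S|$.

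Hilbert spaces are real. The norm of a vector and the operator norm are both written $\|\cdot\|$, and $\|\cdot\|_\HS$ is the Hilbert--Schmidt norm. The operator $\xi \mapsto \pgen{u,\xi}u$ is written $u \otimes u$. Commutators are $[g,h] = ghg^{-1}h^{-1}$.

\subsection{Approximate actions}

The isometry $x \mapsto Rx+u$ is denoted $(R,u)$. Two isometries $(R,u)$ and $(R',u')$ are \emph{$\eta$-close} if $\|R-R'\| \leq \eta$ and $\|u-u'\| \leq \eta$.

\begin{defi}
Let $T \in [2,\infty]$. A \emph{$T$-model} of $G$ is a map $g \mapsto \Phi(g) = (\rho(g),b(g))$ from $B_T$ to the isometries of a Hilbert space, with $\Phi(e) = \mathrm{id}$, such that
\begin{enumerate}\setlength{\itemsep}{0ex}\renewcommand{\labelenumi}{\textup{(\roman{enumi})}}
\item $\Phi(gh)$ and $\Phi(g)\Phi(h)$ are $1/T$-close whenever $|g|+|h| \leq T$;
\item $\sum_{s \in S} b(s) = 0$ and $\max_{s \in S} \|b(s)\| = 1$.
\end{enumerate}
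Its \emph{dimension} is that of the Hilbert space.
\end{defi}

An $\infty$-model is thus an isometric action whose cocycle $b$ is harmonic and normalised. It follows from the definition that $\|b(g)\| \leq 2|g|$, and that $\Phi(g^{-1})$ is $1/T$-close to $\Phi(g)^{-1}$ when $2|g| \leq T$.

\begin{lem}\label{tprod}
Let $\Phi$ be a $T$-model, $\Lambda \geq 1$, $k\Lambda \leq T$ and $\eta \geq 1/T$. Let $g_1,\ldots,g_k \in B_\Lambda$ and let $\Psi_i$ be an isometry $\eta$-close to $\Phi(g_i)$. Then $\Phi(g_1\cdots g_k)$ and $\Psi_1 \cdots \Psi_k$ are $4k^2\Lambda\eta$-close, and their linear parts differ by at most $2k\eta$.
\end{lem}
\begin{proof}
Use induction on $k$. The $k^\text{th}$ factor increases the error on the linear part by at most $1/T + \eta \leq 2\eta$. It increases the error on the translation part by at most $1/T + 2(k-1)\eta\|b(g_k)\| + \eta \leq 4k\Lambda\eta$.
\end{proof}

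New models will be obtained by projecting on almost invariant subspaces.

\begin{lem}\label{tcut}
Let $\Phi$ be a $T$-model and $1/T \leq \eta \leq 10^{-6}$. Let $\Pi$ be an orthogonal projection of finite rank such that $\|\rho(s)\Pi - \Pi\rho(s)\| \leq \eta$ for all $s \in S$, and $\max_{s \in S} \|\Pi b(s)\| \geq \tfrac12$. Then there is an $\eta^{-1/4}$-model on the range of $\Pi$.
\end{lem}
\begin{proof}
Put $T' = \eta^{-1/4}$. For $|g| \leq T'$,
\[
\|\rho(g)\Pi - \Pi\rho(g)\| \leq |g|(\eta + 2/T) \leq \eta' := 3\eta^{3/4}.
\]
Hence the singular values of $\Pi\rho(g)$, restricted to the range of $\Pi$, lie in $[1-\eta',1]$. Let $\rho'(g)$ be the orthogonal factor in its polar decomposition. Then $\|\rho'(g)\Pi - \Pi\rho(g)\| \leq 2\eta'$. Let $b' = \Pi b/\max_s\|\Pi b(s)\|$, which satisfies (ii). If $|g|+|h| \leq T'$, then
\begin{align*}
\|\rho'(gh) - \rho'(g)\rho'(h)\| &\leq 1/T + 6\eta', \\
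\|b'(gh) - b'(g) - \rho'(g)b'(h)\| &\leq 2(1/T + 4\eta'T') \leq 26\,\eta^{1/2}.
\end{align*}
Both bounds are at most $\eta^{1/4}$.
\end{proof}

\subsection{Entropy and the gradient of the heat kernel}

Let $h_n = H(P^{(n)}) - H(P^{(n-1)})$. Since $P^{(N)}$ is supported in $B_N$,
\begin{equation}\label{eqsum}
h_1 + \cdots + h_N = H(P^{(N)}) \leq v(N).
\end{equation}

\begin{lem}\label{tent}
For any $u: B_n \to \rr$ and any $s \in S$,
\[
\Big( \sum_x u(sx)P^{(n-1)}(x) - \sum_x u(x)P^{(n)}(x) \Big)^2 \leq 8|S|^2\, h_n \sum_x u(x)^2 P^{(n)}(x).
\]
\end{lem}
\begin{proof}
For $g \in S \cup \{e\}$ and $x \in B_n$, let $f_g(x) = P^{(n-1)}(g^{-1}x)/P^{(n)}(x)$. One has $\sum_g P(g)f_g = 1$ and $P(s) \geq 1/2|S|$, so $f_s \leq 2|S|$. Expanding the logarithm gives
\[
h_n = \sum_g P(g) \sum_x \big( f_g \ln f_g - f_g + 1 \big)(x)\, P^{(n)}(x).
\]
By Taylor's formula, $f\ln f - f + 1 \geq (f-1)^2/(2\max(1,f))$. Consequently $\sum_x (f_s(x)-1)^2P^{(n)}(x) \leq 8|S|^2h_n$. Now apply the Cauchy--Schwarz inequality to $\sum_x u(x)(f_s(x)-1)P^{(n)}(x)$.
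\end{proof}

This gives a quantitative Liouville property for models.

\begin{lem}\label{tliou}
Assume \eqref{eqsg} and let $N$ be an integer, large enough in terms of $K$ and $|S|$. Let $\Phi$ be a $T$-model with $T \geq 2N$, and $\Theta$ an operator with $\|\Theta\| \leq 1$. If $\|\Theta b(x)\| \leq m$ for all $x \in B_{2N}$, then
\[
\|\Theta b(x)\| \leq |x|\,\big( 2N/T + mN^{-1/3} \big) \qquad \text{for all } x \in B_N.
\]
\end{lem}
\begin{proof}
By \eqref{eqsum} there is an $n \leq N$ with $h_n \leq v(N)/N$, and so $8|S|^2h_n \leq N^{-2/3}$. Fix $y \in B_{N-1}$ and a unit vector $\xi$, and let $u(x) = \pgen{\Theta b(yx),\xi}$. By (i) and (ii), $|\sum_g P(g)u(xg) - u(x)| \leq 1/T$ when $|x|<n$. Hence the two sums on the left of Lemma \ref{tent} are within $n/T$ of $u(s)$ and $u(e)$ respectively. It follows that $\|\Theta b(ys) - \Theta b(y)\| \leq 2N/T + mN^{-1/3}$. Sum this along a geodesic from $e$ to $x$.
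\end{proof}

\section{Small models using random walks}\label{srw}

In this section $G$ is infinite and satisfies \eqref{eqsg}. The first lemma is a case of a theorem of Mok \cite{Mok} and Korevaar \& Schoen \cite{KS}. It is proved here with the coboundaries of \cite[\S3]{Gou}.

\begin{lem}\label{tharm}
$G$ has an $\infty$-model.
\end{lem}
\begin{proof}
Let $\lambda$ be the left regular representation, $\lambda(P) = \sum_g P(g)\lambda(g)$ and $w_n = P^{(n)} = \lambda(P)^n\delta_e$. Consider the cocycles
\[
b_n(g) = \frac{\lambda(g)w_n - w_n}{\max_{s \in S} \|\lambda(s)w_n - w_n\|}.
\]
For any $w \in \ell^2G$,
\begin{equation}\label{eqdir}
\sum_{s \in S} \|\lambda(s)w - w\|^2 = 4|S|\,\pgen{(I-\lambda(P))w,w}.
\end{equation}
So, if $\nu$ is the spectral measure of $\lambda(P)$ at $\delta_e$, which is carried by $[0,1]$,
\[
\Big\| \sum_{s \in S} b_n(s) \Big\|^2 \leq |S|^2\, \frac{\int (1-x)^2x^{2n}\,\mathsf{d}\nu(x)}{\int (1-x)x^{2n}\,\mathsf{d}\nu(x)}.
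\]
As $G$ is infinite, $\nu$ has no atom at $1$. As $\int x^{2n}\mathsf{d}\nu = \|w_n\|^2 \geq 1/|B_n|$ decays subexponentially, $1$ is in the support of $\nu$. Therefore the right-hand side tends to $0$. Since $\|b_n(g)\| \leq |g|$, the sequence $b_n$ defines a cocycle in an ultrapower of $\ell^2G$, and this cocycle satisfies (ii).
\end{proof}

\begin{lem}\label{tsmall}
For infinitely many $n$, $G$ has an $n^{1/12}$-model of dimension at most $C(\ln n)^{1/10}$.
\end{lem}
\begin{proof}
Let $(\rho,b)$ be an $\infty$-model. On Hilbert--Schmidt operators, let $\mathcal{M}$ be the self-adjoint contraction $\mathcal{M}X = \sum_g P(g)\rho(g)X\rho(g)^{-1}$. Put
\[
Q = \sum_g P(g)\, b(g)\otimes b(g) \qquad \text{and} \qquad Q_n = \frac1n \sum_{k=0}^{n-1} \mathcal{M}^kQ.
\]
These operators are positive and $0<\mathrm{tr}\,Q_n = \mathrm{tr}\,Q \leq 1$. The image of the random walk by $b$ is a martingale, hence
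\begin{equation}\label{eqmart}
\sum_x P^{(n)}(x)\, b(x)\otimes b(x) = nQ_n.
\end{equation}

By \eqref{eqsum} and \eqref{eqsg}, there are infinitely many $n$ with $nh_n \leq 2K(\ln n)^{1/10}$. Take a large such $n$ and put $d = 16K|S|^2(\ln n)^{1/10}$. Lemma \ref{tent}, applied to the harmonic function $\pgen{b(\cdot),\xi}$, gives
\begin{equation}\label{eqdom}
\pgen{b(s),\xi}^2 \leq d\,\pgen{Q_n\xi,\xi} \qquad \text{for all } \xi \text{ and all } s \in S.
\end{equation}
Next, $(I-\mathcal{M})Q_n = (Q - \mathcal{M}^nQ)/n$, so
\[
\sum_g P(g)\,\|\rho(g)Q_n - Q_n\rho(g)\|_\HS^2 = 2\pgen{(I-\mathcal{M})Q_n,Q_n}_\HS \leq 4/n.
\]

At most $4d$ eigenvalues of $Q_n$ are $\geq \tfrac{1}{4d}$. Hence $[\tfrac1{4d},\tfrac1{2d}]$ contains an interval $]\theta,\theta'[$ of length at least $1/(20d^2)$ without eigenvalues. Let $\Pi$ be the spectral projection of $Q_n$ for $[\theta',\infty[$. Its rank is at most $4d$. Comparing matrix coefficients in an eigenbasis of $Q_n$ shows that
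\[
\|\rho(s)\Pi - \Pi\rho(s)\| \leq 20d^2\,\|\rho(s)Q_n - Q_n\rho(s)\|_\HS \leq 20d^2\sqrt{8|S|/n} \leq n^{-1/3}.
\]
Finally, pick $s$ with $\|b(s)\| = 1$ and take $\xi = (I-\Pi)b(s)$ in \eqref{eqdom}. This gives $\|\xi\|^4 \leq d\theta\|\xi\|^2$, so $\|\xi\|^2 \leq \tfrac12$ and $\|\Pi b(s)\| \geq \tfrac12$. Lemma \ref{tcut} concludes.
\end{proof}

\section{Lowering the dimension}\label{sdesc}

\begin{prop}\label{tdesc}
Assume \eqref{eqsg}. There is a $D_0 \geq 2$, depending only on $K$ and $|S|$, with the following property. If $G$ has an $e^t$-model of finite dimension $D \geq D_0$ and $t \geq D^9$, then it has an $e^{t/D^6}$-model of dimension at most $D^{1/3}$.
\end{prop}

Fix such a model $\Phi = (\rho,b)$, let $T = e^t$ and set
\begin{gather*}
\eps = e^{-D}, \qquad M = \lfloor e^{D/2} \rfloor, \qquad L = \lceil e^{2D^3} \rceil, \qquad j = \lceil D^{12/5} \rceil, \\
\delta_0 = \exp(-t/D^{5/2}), \qquad \delta = \exp(-t/D^5).
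\end{gather*}
Every inequality of this section is claimed for $D$ large enough, uniformly in $t \geq D^9$. Note that $1/T \leq \delta_0 \leq \delta \leq e^{-D^4}$. Thus any fixed power of $L$ is smaller than any fixed positive power of $1/\delta$; this will be used without comment. Also $3jM2^j \leq L$ and, by \eqref{eqsg},
\begin{equation}\label{eqcount}
v(L^3) \leq CD^{33/10} < j\ln M.
\end{equation}
The elements which will turn out to act as translations are those of
\[
U = \{ g \in B_{2L} \mid \|\rho(g) - I\| \leq \eps \}.
\]
They satisfy $\|b(g)\| \leq 4L$.

\begin{lem}\label{tnet}
Any $x \in G$ can be written $x = g_1\cdots g_k\,y$ with $k = |x|$, $g_i \in U$ and $y \in B_L$.
\end{lem}
\begin{proof}
By comparison of volumes, a set of matrices of norm $1$ at mutual distances $>\eps/2$ has at most $(1+4/\eps)^{D^2} \leq L$ elements. So there is an integer $\ell \in [1,L]$ such that each $z \in B_\ell$ is matched by some $y \in B_{\ell-1}$ with $\|\rho(z)-\rho(y)\| \leq \eps/2$. Then $\|\rho(zy^{-1}) - I\| \leq \eps/2 + 2/T$, so $zy^{-1} \in U$. This shows that $B_{\ell-1}S \subset UB_{\ell-1}$, and the claim follows by induction on $|x|$.
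\end{proof}

\subsection{Elements of $U$ almost commute}

If $O$ is an orthogonal transformation of a Euclidean space, then $O^{-1}-I = -O^{-1}(O-I)$. Hence, for any vector $X$,
\begin{equation}\label{eqconv}
\|(O-I)X\|^2 \leq \|X\|\,\|(O-I)^2X\|.
\end{equation}
Because of this, iterated commutators cannot shrink much faster than the first one does. If they remained larger than the error of the model, they would produce more elements than \eqref{eqcount} allows.

\begin{lem}\label{trot}
If $g,h \in U$, then $\|\rho(g)\rho(h) - \rho(h)\rho(g)\| \leq \delta_0$.
\end{lem}
\begin{proof}
Let $A = \rho(g)$, $Z_0 = \rho(h)$, $Z_{i+1} = [A,Z_i]$ and $\sigma_i = \|Z_i - I\|_\HS$. It suffices to show $\sigma_1 \leq \delta_0$, and one may assume $\sigma_1>0$. One has
\[
\sigma_{i+1} = \|(A-I)(Z_i-I) - (Z_i-I)(A-I)\|_\HS \leq 2\eps\sigma_i.
\]
In particular $\sigma_0 \leq \sqrt{D}\,\eps \leq \tfrac12$ and $\sigma_i \leq \eps$ for $i \geq 1$.

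For a lower bound, write $Z = Z_i$, $Z' = AZA^{-1}$ and $Z'' = AZ'A^{-1}$. Then $\sigma_{i+1} = \|Z'-Z\|_\HS$, and $\sigma_{i+2}$ is the Hilbert--Schmidt norm of
\[
Z''Z'^{-1} - Z'Z^{-1} = (Z''-2Z'+Z)Z'^{-1} + (Z'-Z)(Z'^{-1}-Z^{-1}).
\]
Apply \eqref{eqconv} to the conjugation by $A$ and to $X = Z-I$. It shows that the first term has norm at least $\sigma_{i+1}^2/\sigma_i$. The second has norm at most $\sigma_{i+1}^2$. Hence $\sigma_{i+2}/\sigma_{i+1} \geq \tfrac12\,\sigma_{i+1}/\sigma_i$. Since $\sigma_1/\sigma_0 \geq \sigma_1$,
\begin{equation}\label{eqlow}
\sigma_j \geq 2^{-j^2}\sigma_1^j.
\end{equation}

Consider the $M^j$ products $Z_1^{n_1}\cdots Z_j^{n_j}$ with $0 \leq n_i<M$. Take two of them and let $i$ be the first index where the exponents differ. For $1 \leq n<M$,
\[
\|Z_i^n - I\|_\HS = \|(Z_i-I)(I+Z_i+\cdots+Z_i^{n-1})\|_\HS \geq (1-M\eps)\sigma_i.
\]
In each of the two products, the factors of index $>i$ multiply to a matrix within $M\sum_{k>i}\sigma_k \leq 4M\eps\sigma_i$ of $I$. As the Hilbert--Schmidt distance is bi-invariant, the two products are at distance at least $(1-9M\eps)\sigma_i \geq \sigma_j/2$.

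In $G$, let $z_0 = h$ and $z_{i+1} = [g,z_i]$. The element $z_1^{n_1}\cdots z_j^{n_j}$ is a word with at most $3jM2^j \leq L$ letters $g^{\pm1},h^{\pm1}$, so it lies in $B_{L^3}$. By Lemma \ref{tprod}, its image by $\rho$ is at Hilbert--Schmidt distance at most $2\sqrt{D}L/T \leq \tfrac14T^{-1/2}$ from the corresponding product of matrices. By \eqref{eqcount}, two choices of exponents give the same element of $G$. Therefore $\sigma_j \leq T^{-1/2}$, and \eqref{eqlow} yields $\sigma_1 \leq 2^je^{-t/(2j)} \leq \delta_0$.
\end{proof}

\begin{lem}\label{ttrans}
If $g,h \in U$, then $\|(\rho(g)-I)b(h) - (\rho(h)-I)b(g)\| \leq \delta$.
\end{lem}
\begin{proof}
Let $A = \rho(g)$, $A' = \rho(h)$ and $w = (A-I)b(h) - (A'-I)b(g)$. Assume $w \neq 0$. Taking the scalar product of this expression with $w$ gives
\[
\|w\|^2 \leq 4L\big( \|(A-I)w\| + \|(A'-I)w\| \big).
\]
Exchanging $g$ and $h$ only changes the sign of $w$, so one may assume $\|(A-I)w\| \geq \|w\|^2/(8L)$. Let $w_i = (A-I)^iw$. Then $\|w_{i+1}\| \leq \eps\|w_i\|$, and by \eqref{eqconv} the ratio $\|w_{i+1}\|/\|w_i\|$ is non-decreasing. Thus
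\begin{equation}\label{eqlow2}
\|w_j\| \geq \|w\|^{j+1}(8L)^{-j}.
\end{equation}
Moreover, the sums $\sum_{i=1}^j n_iw_i$ with $0 \leq n_i<M$ are at mutual distances at least $(1-2M\eps)\|w_j\| \geq \|w_j\|/2$.

Let $\tau_u$ be the translation by $u$. The commutator $[\Phi(g),\Phi(h)]$ has linear part $Z = [A,A']$ and translation part $w + (I-Z)(b(h)+A'b(g))$. Let $z = [g,h] \in B_{8L}$. By Lemmas \ref{trot} and \ref{tprod}, $\Phi(z)$ is $9L\delta_0$-close to $\tau_w$. By symmetry, $\Phi(z^{-1})$ is $9L\delta_0$-close to $\tau_{-w}$.

Put $z_0 = z$ and $z_{i+1} = [g,z_i]$. As before, $z_1^{n_1}\cdots z_j^{n_j}$ is a word with at most $L$ letters $g^{\pm1},z^{\pm1}$ and lies in $B_{L^3}$. Since $[\Phi(g),\tau_u] = \tau_{(A-I)u}$, the same word in $\Phi(g)$ and $\tau_w$ is the translation by $\sum n_iw_i$. Lemma \ref{tprod} gives
\[
\Big\| b(z_1^{n_1}\cdots z_j^{n_j}) - \sum_{i=1}^j n_iw_i \Big\| \leq 288L^4\delta_0 \leq \tfrac14\delta_0^{1/2}.
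\]
By \eqref{eqcount} two of these elements coincide, so $\|w_j\| \leq \delta_0^{1/2}$. With \eqref{eqlow2}, this gives $\|w\| \leq 8L\,\delta_0^{1/(2j+2)} \leq \delta$.
\end{proof}

\subsection{Elements of $U$ are almost translations}

Harmonicity has not been used so far in this section. It now serves to remove the rotations.

\begin{lem}\label{tfix}
If $g,h \in U$, then $\|(\rho(g)-I)b(h)\| \leq \delta^{1/13}$.
\end{lem}
\begin{proof}
Let $A = \rho(g)$. For an isometry $\Psi = (R,u)$, put $W(\Psi) = (A-I)u - (R-I)b(g)$. If $\Psi' = (R',u')$, then
\[
W(\Psi\Psi') = W(\Psi) + R\,W(\Psi') + (AR-RA)u'.
\]
Let $N = \lfloor\delta^{-1/4}\rfloor$ and $x \in B_{2N}$. Write $x = g_1\cdots g_ky$ as in Lemma \ref{tnet} and let $\Psi = \Phi(g_1)\cdots\Phi(g_k) = (R,u)$. By Lemma \ref{trot}, the linear part of each partial product commutes with $A$ up to $k\delta_0$. The identity above and Lemma \ref{ttrans} then give
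\[
\|W(\Psi)\| \leq k\delta + 4Lk^2\delta_0 \leq 1.
\]
Hence $\|(A-I)u\| \leq 8L+1$. By Lemma \ref{tprod}, $b(x)$ is within $1$ of $u + Rb(y)$, and $\|b(y)\| \leq 2L$. So $\|(A-I)b(x)\| \leq 12L$ for all $x \in B_{2N}$. Lemma \ref{tliou} with $\Theta = A-I$ yields
\[
\|(A-I)b(h)\| \leq 2L\big( 2N/T + 12LN^{-1/3} \big) \leq \delta^{1/13}. \qedhere
\]
\end{proof}

\begin{lem}\label{trank}
There is a subspace $E$ of dimension at most $CD^{3/10}$ such that $b(x)$ is within $\delta^{1/200}$ of $E$ for all $x \in B_{D+1}$.
\end{lem}
\begin{proof}
Let $\gamma = \delta^{1/26}$. If $g_1,\ldots,g_k \in U$, Lemma \ref{tfix} shows that $\rho(g_1)\cdots\rho(g_{i-1})b(g_i)$ is within $k\gamma^2$ of $b(g_i)$. So, by Lemma \ref{tprod},
\begin{equation}\label{eqadd}
\Big\| b(g_1\cdots g_k) - \sum_{i=1}^k b(g_i) \Big\| \leq 2k^2\gamma^2 \qquad \text{for } k \leq 1/\gamma.
\end{equation}

Choose successively $a_1,a_2,\ldots \in U$ so that $b(a_i)$ is at distance $>\gamma$ from the span of $b(a_1),\ldots,b(a_{i-1})$. This stops after $r \leq D$ steps. Let $E$ be the span of $b(a_1),\ldots,b(a_r)$, so that $b(U)$ is within $\gamma$ of $E$.

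The sums $\sum n_ib(a_i)$ with integers $0 \leq n_i<L$ are at mutual distances $>\gamma$, as one sees by looking at the last index where they differ. Since $2(DL)^2\gamma^2<\gamma/2$, \eqref{eqadd} shows that the $L^r$ elements $a_1^{n_1}\cdots a_r^{n_r}$ are distinct. They lie in $B_{L^3}$. By \eqref{eqcount}, $r \leq v(L^3)/\ln L \leq CD^{3/10}$.

Let $\Theta$ be the orthogonal projection on $E^\perp$ and $N = \lfloor\gamma^{-1/2}\rfloor$. For $x = g_1\cdots g_ky \in B_{2N}$ as in Lemma \ref{tnet}, \eqref{eqadd} gives
\[
\|\Theta b(x)\| \leq k\gamma + 2k^2\gamma^2 + \|b(y)\| + 1/T \leq 3L.
\]
Note that $N^{-1/3} \leq 2\delta^{1/156}$. By Lemma \ref{tliou}, every $x \in B_{D+1}$ satisfies
\[
\|\Theta b(x)\| \leq (D+1)\big(2N/T + 3LN^{-1/3}\big) \leq \delta^{1/200}. \qedhere
\]
\end{proof}

Nothing ensures that $E$ is almost invariant, so it has to be replaced by a spectral subspace.

\begin{proof}[Proof of Proposition \ref{tdesc}]
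Let $\eta = \delta^{1/200}$ and $r = \dim E$; by (ii), $r \geq 1$. Define positive operators $Y_0,\ldots,Y_r$ by
\[
Y_0 = \sum_{s \in S} b(s)\otimes b(s), \qquad Y_{k+1} = Y_k + \sum_{s \in S}\rho(s)Y_k\rho(s)^{-1}.
\]
Each $Y_k$ is a sum of at most $(|S|+1)^{D+1}$ operators $u \otimes u$, where $u = \rho(s_1)\cdots\rho(s_i)b(s)$ and $i \leq k$. With $x = s_1\cdots s_i$, such a vector is within $(2D+1)/T$ of $b(xs)-b(x)$. It is therefore within $3\eta$ of $E$. So, for a unit vector $\xi \in E^\perp$,
\[
\pgen{Y_k\xi,\xi} \leq 9(|S|+1)^{D+1}\eta^2 \leq \eta.
\]
Thus $Y_k$ has at most $r$ eigenvalues $>\eta$. Its largest eigenvalue is at least $1$.

Let $\kappa = \eta^{1/(r+1)^2}$. Among the $(r+1)^2$ intervals $]\kappa^{i+1},\kappa^i[$ with $0 \leq i<(r+1)^2$, there is one, say $]\kappa\theta,\theta[$, which contains no eigenvalue of any $Y_k$. Let $\Pi_k$ be the spectral projection of $Y_k$ for $[\theta,\infty[$. Its rank lies in $\{1,\ldots,r\}$ and does not decrease with $k$. So there is a $k<r$ for which $\Pi_k$ and $\Pi_{k+1}$ have the same rank.

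Let $R$ be either $I$ or one of the $\rho(s)$. Then $\theta R\Pi_kR^{-1} \leq RY_kR^{-1} \leq Y_{k+1}$. Multiplying on both sides by $I-\Pi_{k+1}$ gives $\|(I-\Pi_{k+1})R\Pi_k\|^2 \leq \kappa$. For two orthogonal projections of the same finite rank, $\|\Pi-\Pi'\| = \|(I-\Pi')\Pi\|$. Hence $\|R\Pi_kR^{-1} - \Pi_{k+1}\| \leq \sqrt\kappa$. Comparing the cases $R = I$ and $R = \rho(s)$,
\[
\|\rho(s)\Pi_k - \Pi_k\rho(s)\| \leq 2\sqrt\kappa \leq \exp(-4t/D^6).
\]
The last inequality holds because $(r+1)^2 \leq CD^{3/5}$, so that $\ln(1/\kappa) \geq t/(CD^{28/5})$.

Lastly, $b(s)\otimes b(s) \leq Y_k$ gives $\|(I-\Pi_k)b(s)\|^2 \leq \kappa$, so $\max_s\|\Pi_kb(s)\| \geq \tfrac12$. Lemma \ref{tcut} provides an $e^{t/D^6}$-model of dimension at most $r \leq D^{1/3}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tact}]
Fix $t_0 \geq 1$. By Lemma \ref{tsmall}, there is an $e^t$-model whose dimension $D$ satisfies $t \geq t_0D^9$. Choose such a model with $D$ minimal. If $D \geq D_0$, Proposition \ref{tdesc} gives an $e^{t'}$-model of dimension $D' \leq D^{1/3}<D$ with
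\[
t' = t/D^6 \geq t_0D^3 \geq t_0D'^9.
\]
This contradicts minimality, so $D<D_0$.

Letting $t_0 \to \infty$, one finds $T_i$-models on a fixed space $\rr^D$ with $T_i \to \infty$. Since $\|b(g)\| \leq 2|g|$ in each of them, a subsequence converges pointwise to an $\infty$-model on $\rr^D$. Taking the trace in \eqref{eqmart} shows that the orbit of $0$ is unbounded.
\end{proof}

\begin{rem}
The net of Lemma \ref{tnet} is what keeps the method away from larger gaps. Its size is exponential in $D^2$ and it has to fit in the ball where the model is defined. So $t$ must exceed a power of $D$, while Lemma \ref{tsmall} only bounds $D$ by the derivative of $t \mapsto v(e^t)$. \hfill $\Diamond$
\end{rem}

\section{From actions to nilpotency}\label{snil}

The following classical results are used. All groups in this list are finitely generated.
\begin{enumerate}\setlength{\itemsep}{0ex}\renewcommand{\labelenumi}{\textbf{(\alph{enumi})}}
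\item A linear group without non-abelian free subgroups is virtually solvable (Tits \cite{Tits}).
\item If a group has subexponential growth, any normal subgroup with solvable quotient is finitely generated (Rosset \cite{Ros}).
\item A virtually polycyclic group of subexponential growth is virtually nilpotent (Wolf \cite{Wolf}).
\item If the $c^\text{th}$ term of the upper central series of $J$ has finite index, then $\gamma_{c+1}(J)$ is finite (Baer, see \cite[14.5.1]{Rob}). Here $\gamma_i$ denotes the lower central series.
\item A residually nilpotent group with $\ln|B_n| = \mathsf{o}(\sqrt n)$ is virtually nilpotent (Grigorchuk \cite{Gri89}, Lubotzky \& Mann \cite{LM}; see also \cite{Gri14}).
\end{enumerate}

\begin{lem}\label{thirsch}
If $G$ satisfies \eqref{eqsg} and is not virtually nilpotent, then it has virtually nilpotent quotients of arbitrarily large Hirsch length.
\end{lem}
\begin{proof}
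Let $N \lhd G$ be such that $G/N$ is virtually nilpotent; to begin with, take $N = G$. By (c), $N$ is infinite. By (b), applied to a finite index subgroup of $G$, it is finitely generated. So Theorem \ref{tact} applies to $N$. Together with (a), it shows that $N$ has an infinite virtually solvable quotient. Hence a finite index subgroup $N_1$ of $N$ has infinite abelianisation, and $N_1$ may be taken characteristic in $N$.

The group $G/[N_1,N_1]$ is virtually polycyclic, hence virtually nilpotent by (c). Its Hirsch length is larger than that of $G/N$. Now repeat with $[N_1,N_1]$ in place of $N$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tmain}]
Assume $G$ is not virtually nilpotent and let $\bar G$ be one of the quotients of Lemma \ref{thirsch}. Let $N \lhd \bar G$ be torsion-free, nilpotent and of finite index. Put $V = H_1(N;\qq)$ and $r = \dim V$. Let $\bar J \supset N$ be the kernel of the action of $\bar G$ on $V$, and $J$ its preimage in $G$.

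The group $G/J$ is a finite subgroup of $\mathrm{GL}_r(\zz)$, so it embeds in $\mathrm{GL}_r(\zz/3\zz)$ by Minkowski's lemma. Thus $J$ has index at most $3^{r^2}$, and it is generated by elements of length at most $2\cdot3^{r^2}$. Since $\bar J$ acts trivially on $V$, the transfer gives $H_1(\bar J;\qq) \cong V$. So $r$ of these generators, say $a_1,\ldots,a_r$, have linearly independent images in $V$. The products $a_1^{n_1}\cdots a_r^{n_r}$ with $0 \leq n_i<3^{r^2}$ are then distinct, and
\[
r^3\ln 3 \leq v\big(2r\,9^{r^2}\big) \leq Cr^{11/5}.
\]
Hence $r$, and with it the index of $J$, is bounded independently of $\bar G$. There are only finitely many subgroups of a given index. So one subgroup $J$ occurs for quotients $\bar G$ of arbitrarily large Hirsch length.

Let $c$ be the class of $N$ and let $N_i$ consist of the elements of $N$ with a non-zero power in $\gamma_i(N)$. These are characteristic subgroups and $N_{c+1} = \{e\}$. Each $N_i/N_{i+1}$ is torsion-free abelian, and $(N_i/N_{i+1})\otimes\qq$ is an equivariant quotient of $V^{\otimes i}$. So $\bar J$ acts trivially on $N_i/N_{i+1}$. It follows that $N$ lies in the $c^\text{th}$ term of the upper central series of $\bar J$. By (d), $\bar J/\gamma_{c+1}(\bar J)$ is a nilpotent group with the same Hirsch length as $\bar G$.

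Thus $J$ has nilpotent quotients of unbounded Hirsch length. The group $J/\bigcap_i\gamma_i(J)$ is then residually nilpotent but not virtually nilpotent. As it satisfies \eqref{eqsg}, this contradicts (e).
\end{proof}

\begin{proof}[Proof of Corollary \ref{tret}]
By concavity of $\ln$, $H(P^{(n)}) \geq -\ln P^{(2n)}(e)$. So in both cases $-\ln P^{(2n)}(e) \leq K(\ln 2n)^{11/10}$.

The rest is the argument of Coulhon \& Saloff-Coste \cite{CSC}. Let $f = P^{(k)}$ and let $f_r$ be the average of $\lambda(g)f$ over $g \in B_r$. Then $\|f_r\|^2 \leq 1/|B_r|$ and, by \eqref{eqdir}, $\|f-f_r\|^2 \leq 4|S|r^2\pgen{(I-\lambda(P))f,f}$. As long as $\|f\|^2 \geq 4/|B_r|$, one has $\|f-f_r\| \geq \|f\|/2$, and so
\[
\|\lambda(P)f\|^2 \leq \pgen{\lambda(P)f,f} \leq \Big(1-\frac{1}{16|S|r^2}\Big)\|f\|^2.
\]
Therefore $P^{(2n)}(e) \leq \max\big(4/|B_r|,\ e^{-n/(16|S|r^2)}\big)$. Take $n = r^3$ with $r$ large. The second term is then smaller than $P^{(2n)}(e)$, so $v(r) \leq \ln 4 + K(\ln 2r^3)^{11/10}$. Theorem \ref{tmain} applies.
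\end{proof}

\section{Some known gaps}\label{stab}

In each class of the table, a group whose growth is strictly below the threshold is virtually nilpotent.

\begin{center}
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{l|c|l}
Class of groups & Threshold & Reference \\ \hline\hline
Linear & $e^n$ & \cite{Tits}, \cite{Mil}, \cite{Wolf} \\ \hline
Elementary amenable & $e^n$ & \cite{Chou} \\ \hline
Residually nilpotent & $e^{\sqrt n}$ & \cite{Gri89}, \cite{LM} \\ \hline
Residually solvable & $e^{n^c}$ for some $c>0$ & \cite{Wil} \\ \hline
All groups, at one large scale & $n^{c(\ln\ln n)^c}$ for some $c>0$ & \cite{ST} \\ \hline
All groups, at all large scales & $n^{(\ln n)^{1/10}}$ & Theorem \ref{tmain}
\end{tabular}
\end{center}

The examples are still far above the last line. For instance, the first Grigorchuk group has growth $\exp(n^{\nu+\mathsf{o}(1)})$ with $\nu \approx 0.767$, by Bartholdi \cite{Bar} and Erschler \& Zheng \cite{EZ}. Two intermediate steps towards Grigorchuk's conjecture suggest themselves.

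\begin{ques}
Is every group with $|B_n| \preceq n^{\ln n}$ virtually nilpotent? For some $c>0$, is it enough that $|B_n| \leq n^{(\ln n)^c}$ for a single large $n$?
\end{ques}

\end{document}
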